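\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\U{\mathbf{U}}
\def\SU{\mathbf{SU}}
\def\GL{\mathrm{GL}}
\def\Fr{\mathrm{Fr}}
\def\rk{\mathrm{rk}}
\def\MM{\mathcal{M}}
\def\WW{\mathbf{W}}
\def\ww{\mathbf{w}}
\def\Xhat{\widehat{X}}
\def\dens{\overline{d}}
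\def\llangle{\langle\!\langle}
\def\rrangle{\rangle\!\rangle}

\title{Solving equations in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an equation over a finite group has a solution in a finite overgroup, provided that it does not become trivial when its coefficients are deleted. This was conjectured by Klyachko and Thom.
The proof uses the degree of word maps on a moduli of unitary representations attached to an infinite periodic covering of a $2$-complex. The resulting solution is then replaced by a periodic one over a finite field.
The same coverings show that Larsen's conjecture on word maps of $\SU(N)$, which we observe to be false in its exact form, holds up to an error of bounded rank.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A classical theorem of Murray Gerstenhaber and Oscar Rothaus says that an equation $w(x)=1$ with coefficients in a finite group $G$ can be solved in a finite group containing $G$, provided that the exponent sum of $x$ is not zero~\cite{GR}.
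Some hypothesis is needed, since $xgx^{-1}=g'$ has no solution when $g$ and $g'$ have different orders.
An equation in several variables is an element $w\in G*F$, where $F$ is the free group on $x_1,\ldots,x_n$. The role of the exponent sum is then played by the \textit{content} $\varepsilon(w)\in F$, the word obtained by deleting the coefficients.
Anton Klyachko and Andreas Thom conjectured that an equation with nontrivial content always has a solution in some overgroup of $G$, and that the overgroup can be taken to be finite when $G$ is finite~\cite{KT}.
In this article we prove their conjecture for finite groups.

\begin{maintheorem}\label{thmA}
Let $G$ be a finite group and let $w\in G*F$ satisfy $\varepsilon(w)\neq 1$.
Then there are a finite group $H\supseteq G$ and elements $h_1,\ldots,h_n\in H$ such that $w(h_1,\ldots,h_n)=1$.
\end{maintheorem}

If $\varepsilon(w)\notin[F,F]$, this follows from~\cite{GR}.
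Klyachko and Thom went one step down the lower central series, using the mod $p$ cohomology of projective unitary groups.
Later, Martin Nitsche and Thom dealt with every content, but without finiteness of the overgroup.
To state their result, we associate to a system $\ww=(w_1,\ldots,w_r)$ of elements of $G*F$ the $2$-complex $X(\ww)$ of the presentation
$\langle x_1,\ldots,x_n\mid \varepsilon(w_1),\ldots,\varepsilon(w_r)\rangle$.

\begin{theorem}[{Klyachko--Thom~\cite{KT}}]\label{thmKT}
Let $G$ be a finite group and let $n=2$. If $\varepsilon(w)\notin[F,[F,F]]$, then $w=1$ has a solution in a finite overgroup of $G$.
\end{theorem}

\begin{theorem}[{Nitsche--Thom~\cite{NT}}]\label{thmNT}
Let $G$ be a hyperlinear group. If some covering of $X(\ww)$ has trivial second homology, then $\ww$ has a solution in an overgroup of $G$.
\end{theorem}

To our knowledge, Theorem~\ref{thmKT} was the best general result on finite overgroups.
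For arbitrary coefficient groups, a proof of the Kervaire conjecture has recently appeared~\cite{OpenAI}; our concern here is the finiteness of the overgroup.
This is a real restriction: under the hypothesis of Theorem~\ref{thmNT}, a system of two equations over a finite group may have no solution in any finite overgroup (Remark~\ref{remarkTwoEquations}).

We say that a covering $\Xhat\to X$, not necessarily connected, is \textit{periodic} if $\Z$ acts freely on $\Xhat$ by deck transformations with compact quotient.
Theorem~\ref{thmA} is the combination of the following two results.

\begin{maintheorem}\label{thmB}
Let $\ww$ be a finite system of equations over a finite group $G$.
If $X(\ww)$ has a periodic covering $\Xhat$ with $H_2(\Xhat;\Z)=0$, then $\ww$ has a solution in a finite overgroup of $G$.
\end{maintheorem}

\begin{maintheorem}\label{thmC}
Let $1\neq u\in F$. Then the $2$-complex of $\langle x_1,\ldots,x_n\mid u\rangle$ has a periodic covering $\Xhat$ with $H_2(\Xhat;\Z)=0$.
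\end{maintheorem}

Theorem~\ref{thmA} also gives information about infinite coefficient groups. When $G$ is free, part (i) below is a profinite form of Magnus' Freiheitssatz.

\begin{corollary}\label{coroInfinite}
Let $G$ be any group and let $w\in G*F$ satisfy $\varepsilon(w)\neq 1$.
\begin{enumerate}[label=(\roman*)]
\item The map $G\to (G*F)/\llangle w\rrangle$ induces an injection of profinite completions.
\item If $G$ is residually finite, then $w=1$ has a solution in a residually finite overgroup of $G$.
\item If $G$ is Philip Hall's universal locally finite group, then the map $G^n\to G$ induced by $w$ is surjective.
\end{enumerate}
\end{corollary}

To prove Theorem~\ref{thmB} we start from the degree argument of~\cite{GR}, stated in the language of moduli that Iv\'an Sadofschi Costa used in a related argument for finite group actions on contractible $2$-complexes~\cite{SC}.
One fixes a unitary representation $\rho_0$ of the finite group and forms a compact moduli $\MM$ of representations of a larger group $\Gamma$, all built from $\rho_0$.
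The relators induce a map $\WW$ from $\MM$ to a product of unitary groups. A homological hypothesis makes the dimensions match, and the degree of $\WW$ forces the existence of a representation that kills the relators.

In our setting the homological hypothesis cannot hold on a finite covering: if $\varepsilon(w)\in[F,F]$, the sum of all the $2$-cells of such a covering is a cycle.
We therefore apply the degree argument on $\Xhat$, where it solves an infinite system of equations in one fixed group $\U(m)$.
This system is invariant under a shift, so its solutions are the orbits of an algebraic correspondence.
Because $m$ is fixed, Ehud Hrushovski's twisted Lang--Weil theorem then produces a periodic orbit over a finite field.
This orbit is a solution on a finite covering, and it yields the group $H$.

Several ingredients are borrowed.
The passage from coverings to overgroups goes back to Levin~\cite{Levin} and Howie~\cite{Howie}, and its combination with unitary groups is the idea behind Theorem~\ref{thmNT}.
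Borisov and Sapir used Frobenius-twisted periodic points to find finite quotients of mapping tori~\cite{BS}.
Ovchinnikov, Pogudin and Scanlon used Hrushovski's theorem to extend partial solutions of difference equations~\cite{OPS}, and Proposition~\ref{propPeriodic} is close to their work. Our proof of it uses a density argument in the style of~\cite{BGT}.
The proof of Theorem~\ref{thmC} is an elementary version of Kielak's leading term argument~\cite{Kielak} along the towers introduced by Agol~\cite{Agol}.

Theorem~\ref{thmC} has a second application.
Michael Larsen conjectured that every nontrivial word induces a surjective map $\SU(N)^n\to\SU(N)$ once $N$ is large (see~\cite{ET,ST}).
Elkasapy and Thom proved surjectivity for two-variable words outside the second derived subgroup, when $N$ has no small prime factors~\cite{ET}.
Schneider and Thom proved that, for any nontrivial word, each unitary matrix differs from a value of the word by a matrix of rank $o(N)$~\cite{ST}.
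We show that the error can be bounded, and that it cannot always be removed.

\begin{maintheorem}\label{thmD}
For each $1\neq u\in F$ there is a constant $c$ such that, for all $N$ and all $g\in\SU(N)$, there are $a_1,\ldots,a_n\in\SU(N)$ with $\rk(u(a_1,\ldots,a_n)-g)\leq c$.
On the other hand, the word $[x_1^2,\,x_2x_1x_2^{-1}]$ is not surjective on $\SU(N)$ for any even $N$.
\end{maintheorem}

The element that this word misses is central, so the version of Larsen's conjecture for the groups $\mathbf{PSU}(N)$ is not decided here.

\section{The results of Hrushovski and Varshavsky}\label{sectionFrobenius}

We need two facts from algebraic geometry.
The first is due to Hrushovski~\cite{Hrushovski}, and Varshavsky gave a geometric proof of it.
If $B$ is a scheme over $\F_q$, we write $\Fr_q$ for the map on $B(\overline{\F}_q)$ that raises coordinates to the $q$-th power.

\begin{theorem}[{\cite[Theorem 0.1]{Varshavsky}}]\label{thmFrobenius}
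Let $B$ and $T$ be irreducible affine schemes of finite type over $\overline{\F}_q$, with $B$ defined over $\F_q$.
Let $c_1,c_2\colon T\to B$ be dominant morphisms.
Then for every sufficiently large $s$ there is a point $a\in T(\overline{\F}_q)$ with $c_2(a)=\Fr_q^s(c_1(a))$.
\end{theorem}

The second fact lets us carry these hypotheses from $\C$ to positive characteristic.

\begin{proposition}[{\cite[9.6.1 and 9.7.7]{EGA}}]\label{propSpreading}
Let $R\subseteq\C$ be a finitely generated ring and let $c\colon\mathcal{T}\to\mathcal{B}$ be a morphism of schemes of finite type over $R$.
Suppose that $\mathcal{T}_\C$ and $\mathcal{B}_\C$ are irreducible and that $c_\C$ is dominant.
Then there is $0\neq f\in R$ such that, for every homomorphism from $R[1/f]$ to an algebraically closed field $k$, the schemes $\mathcal{T}_k$ and $\mathcal{B}_k$ are irreducible and $c_k$ is dominant.
\end{proposition}

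Recall also that the quotient of a finitely generated ring by a maximal ideal is a finite field.

\section{A reduction}\label{sectionReduction}

Here we lift a system $\ww=(w_1,\ldots,w_r)$ over $G$ to a covering of $X=X(\ww)$, and we show that it is enough to solve the lifted system on some finite covering.

A covering $X'\to X$ is determined by its vertex set $V$, which is a right $F$-set on which every $\varepsilon(w_j)$ acts trivially.
Its set of edges is $E=V\times\{1,\ldots,n\}$, where $(v,i)$ goes from $v$ to $vx_i$.
It has one $2$-cell $(v,j)$ for each $v\in V$ and $1\leq j\leq r$, attached along the path that spells $\varepsilon(w_j)$ starting at $v$.
Let $F(E)$ be the free group with basis $\{y_e: e\in E\}$.

\begin{definition}\label{defLift}
Write
\[w_j=g_0\,x_{i_1}^{\delta_1}\,g_1\cdots x_{i_L}^{\delta_L}\,g_L,\qquad g_s\in G,\quad\delta_s=\pm1.\]
Given $v\in V$, put $v_0=v$ and $v_s=v_{s-1}x_{i_s}^{\delta_s}$.
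Let $e_s=(v_{s-1},i_s)$ if $\delta_s=1$ and $e_s=(v_s,i_s)$ if $\delta_s=-1$.
We define
\[w_{(v,j)}=g_0\,y_{e_1}^{\delta_1}\,g_1\cdots y_{e_L}^{\delta_L}\,g_L\in G*F(E).\]
The \textit{lifted system} of $X'$ consists of the equations $w_f=1$, one for each $2$-cell $f$ of $X'$.
\end{definition}

\begin{remark}\label{remarkExponents}
The exponent sum of $y_e$ in $w_f$ is the coefficient of $e$ in the cellular boundary $\partial f$.
Thus $H_2(X';\Z)=0$ if and only if the exponent vectors of the words $w_f$ are linearly independent.
\end{remark}

\begin{lemma}\label{lemmaWreath}
Let $X'\to X$ be a finite covering. If its lifted system has a solution in a finite group $U\supseteq G$, then $\ww$ has a solution in a finite overgroup of $G$.
\begin{proof}
Let $\tau=(\tau_e)_{e\in E}$ be the solution.
Let $H$ be the group of permutations of the finite set $U\times V$, acting on the right.
We embed $G$ in $H$ and define $h_i\in H$ by
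\[(a,v)\cdot g=(ag,v),\qquad (a,v)\cdot h_i=(a\,\tau_{(v,i)},\,vx_i).\]
Then $(a,v)\cdot h_i^{-1}=(a\,\tau_{(vx_i^{-1},i)}^{-1},\,vx_i^{-1})$.
Reading $w_j$ letter by letter, we get
\[(a,v)\cdot w_j(h_1,\ldots,h_n)=(a\,w_{(v,j)}(\tau),\,v\,\varepsilon(w_j))=(a,v).\qedhere\]
\end{proof}
\end{lemma}

\section{A moduli of representations of $\Gamma=G*F(E)$}\label{sectionModuli}

Let $X'\to X$ be any covering, with edge set $E$, and let $\Gamma=G*F(E)$.
Fix a representation $\rho_0\colon G\to\U(m)$.
The representations of $\Gamma$ in $\U(m)$ that restrict to $\rho_0$ are parametrized by the compact space
\[\MM=\prod_{e\in E}\U(m).\]
The point $\tau\in\MM$ corresponds to the representation $\rho_\tau$ with $\rho_\tau(y_e)=\tau_e$.
This is the analogue, for an infinite graph with trivial edge groups, of the moduli used in~\cite{SC}.

Each word $w\in\Gamma$ induces a continuous map $W\colon\MM\to\U(m)$, given by $\tau\mapsto\rho_\tau(w)$, which depends on finitely many coordinates.
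For a finite set $E_0\subseteq E$, we denote by $\MM(E_0)$ the closed manifold of those $\tau\in\MM$ with $\tau_e=1$ for $e\notin E_0$.

By Hopf's theorem, $H^*(\U(m);\Q)$ is an exterior algebra on $m$ primitive classes $z_1,\ldots,z_m$ of odd degree.
Let $z_{a,e}\in H^*(\MM(E_0);\Q)$ be the pullback of $z_a$ under the projection $\tau\mapsto\tau_e$.

\begin{lemma}\label{lemmaPullback}
Let $w\in\Gamma$ and let $n_e$ be the exponent sum of $y_e$ in $w$.
Then on $\MM(E_0)$ we have $W^*z_a=\sum_{e\in E_0}n_e\,z_{a,e}$.
\begin{proof}
Since $z_a$ is primitive, $(\alpha\beta)^*z_a=\alpha^*z_a+\beta^*z_a$ for the pointwise product of two maps $\alpha,\beta$ with values in $\U(m)$.
Constant maps pull $z_a$ back to $0$, and hence $(\alpha^{-1})^*z_a=-\alpha^*z_a$.
The map $W$ is a product of constant maps, projections and inverses of projections.
\end{proof}
\end{lemma}

\section{The degree of $\WW$}\label{sectionDegree}

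We keep the notation of the previous section and write $W_f$ for the map induced by $w_f$.
The following is the computation of Gerstenhaber and Rothaus~\cite{GR}, applied to a finite part of the covering.

\begin{proposition}\label{propDegree}
Let $\Phi$ be a finite set of $2$-cells of $X'$ whose boundaries are linearly independent.
Then the map $\WW=(W_f)_{f\in\Phi}\colon\MM\to\U(m)^\Phi$ is surjective.
\begin{proof}
By Remark~\ref{remarkExponents} there is a set $E_0\subseteq E$, with $|E_0|=|\Phi|$, such that the square matrix $M$ of exponent sums of the $y_e$ ($e\in E_0$) in the $w_f$ ($f\in\Phi$) is nonsingular.
The restriction $\WW\colon\MM(E_0)\to\U(m)^\Phi$ is a map between closed, connected, orientable manifolds of the same dimension.
By Lemma~\ref{lemmaPullback},
\[\prod_{f\in\Phi}W_f^*z_a=\pm\det(M)\prod_{e\in E_0}z_{a,e}\qquad\text{for }a=1,\ldots,m.\]
Taking the product over $a$, we see that the degree is $\pm\det(M)^m$, which is not zero.
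\end{proof}
\end{proposition}

\begin{corollary}\label{coroUnitarySolution}
If $H_2(X';\Z)=0$, then there is $\tau\in\MM$ with $\rho_\tau(w_f)=1$ for every $2$-cell $f$ of $X'$.
\begin{proof}
By Proposition~\ref{propDegree}, the closed sets $W_f^{-1}(1)$ have the finite intersection property, and $\MM$ is compact.
\end{proof}
\end{corollary}

\section{Periodic points}\label{sectionPeriodic}

Let $R_0\subseteq\C$ be a finitely generated ring, let $S$ be an affine scheme of finite type over $R_0$, and let $Z\subseteq S\times S$ be a closed subscheme.
Given a field $k$ and a homomorphism $R_0\to k$, a \textit{path} over $k$ is a finite or infinite sequence $p_0,p_1,\ldots$ in $S(k)$ with $(p_i,p_{i+1})\in Z(k)$ for all $i$.
The paths $(p_0,\ldots,p_l)$ are the points of a closed subscheme $P_l\subseteq S^{l+1}$.
The aim of this section is to turn an infinite path over $\C$ into a periodic path over a finite field.

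The \textit{upper density} of $I\subseteq\N$ is $\dens(I)=\limsup_{N\to\infty}|I\cap[0,N)|/N$.
It is invariant under translation and finitely subadditive.

\begin{lemma}\label{lemmaRecurrence}
If $\dens(I)>0$, then there is $l\geq1$ such that $\{i\in I: i+l\in I\}$ has positive upper density.
\begin{proof}
Otherwise any two distinct translates of $I$ meet in a set of density zero.
Then the union of the translates $I,I+1,\ldots,I+t-1$ has upper density $t\cdot\dens(I)$, which is impossible for $t>1/\dens(I)$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lemmaDominantCycle}
Suppose that there is an infinite path over $\C$.
Then there are $l\geq1$ and irreducible Zariski closed sets $B\subseteq S(\C)$ and $T\subseteq P_l(\C)$ such that the first and the last coordinate projections both map $T$ onto dense subsets of $B$.
\begin{proof}
Let $(p_i)_{i\geq0}$ be the path.
Call a closed set $B\subseteq S(\C)$ \textit{frequent} if $\{i: p_i\in B\}$ has positive upper density.
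The set $S(\C)$ is frequent and Noetherian, so there is a minimal frequent closed set $B$.
By subadditivity, $B$ is irreducible.

Apply Lemma~\ref{lemmaRecurrence} to $I=\{i:p_i\in B\}$ to obtain $l$.
The closed set
\[P_l(\C)\cap\bigl(B\times S(\C)^{l-1}\times B\bigr)\]
contains the segment $(p_i,\ldots,p_{i+l})$ for all $i$ in a set of positive upper density.
Let $T$ be minimal among its closed subsets with this property. Again $T$ is irreducible.

The closure of the first projection of $T$ is a frequent subset of $B$, so it equals $B$.
Since upper density is invariant under translation, the closure of the last projection is frequent too, and so it also equals $B$.
\end{proof}
\end{lemma}

\begin{proposition}\label{propPeriodic}
Suppose that there is an infinite path over $\C$.
Then there are a finite field $\F$, a homomorphism $R_0\to\F$ and an infinite periodic path over $\F$.
\begin{proof}
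Take $l$, $B$ and $T$ as in Lemma~\ref{lemmaDominantCycle}.
Finitely many coefficients suffice to define $B$ and $T$ and to express the inclusions between their ideals.
Hence there are a finitely generated ring $R$, with $R_0\subseteq R\subseteq\C$, and closed subschemes
\[\mathcal{B}\subseteq S_R,\qquad\mathcal{T}\subseteq (P_l)_R\cap(\mathcal{B}\times S_R^{l-1}\times\mathcal{B})\]
that give $B$ and $T$ over $\C$.
Apply Proposition~\ref{propSpreading} to the first and the last projections $\mathcal{T}\to\mathcal{B}$, and invert in $R$ the two elements obtained.
Then choose a maximal ideal of $R$, with residue field $\F_q$.

Over $\overline{\F}_q$, the two projections satisfy the hypotheses of Theorem~\ref{thmFrobenius}.
So there are $s\geq1$ and a path $(a_0,\ldots,a_l)$ over $\overline{\F}_q$ such that $a_l=\Fr_q^s(a_0)$.
We extend this sequence by the rule $a_{i+l}=\Fr_q^s(a_i)$ for all $i\geq0$.
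Since $Z$ is defined over $\F_q$, it is preserved by $\Fr_q$, and the extended sequence is a path.

Let $\F$ be a finite extension of $\F_q$ that contains the coordinates of $a_0,\ldots,a_l$.
Then all the $a_i$ lie in $S(\F)$. As $\Fr_q^s$ has finite order on $\F$, the path is periodic.
\end{proof}
\end{proposition}

\section{Coverings of one-relator complexes}\label{sectionCoverings}

In this section we prove Theorem~\ref{thmC}.
Fix $1\neq u\in F$ and let $X$ be the $2$-complex of $\langle x_1,\ldots,x_n\mid u\rangle$.
If $K\triangleleft F$ contains $u$ and $\Lambda=F/K$, we denote by $X_\Lambda$ the covering with vertex set $\Lambda$.
Its cellular chain complex consists of free left $\Z[\Lambda]$-modules, and the boundary in degree $2$ is given by Fox derivatives:
\begin{equation}\label{eqBoundary}
\partial\colon\Z[\Lambda]\to\Z[\Lambda]^n,\qquad y\mapsto\Bigl(y\,\frac{\partial u}{\partial x_1},\ldots,y\,\frac{\partial u}{\partial x_n}\Bigr).
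\end{equation}

We define a tower of subgroups, starting with $F_0=F$.
Suppose that $F_i$ is a normal subgroup of finite index in $F$ that contains $u$.
Let $A_i=F_i/K_i$ be the largest torsion-free abelian quotient of $F_i/\llangle u\rrangle$, where the normal closure is taken in $F$.
It is free abelian of finite rank, possibly zero.
Let $F_{i+1}$ be the preimage of $2A_i$ in $F_i$.
Both $K_i$ and $F_{i+1}$ are normal in $F$ and contain $u$, and $F_{i+1}$ has finite index.
We have $K_i\leq F_{i+1}$. We also have $K_{i+1}\leq K_i$, because the map $F_{i+1}\to A_i$ factors through $A_{i+1}$.

\begin{lemma}\label{lemmaIntersection}
The subgroup $F_\infty=\bigcap_iF_i$ is contained in every $K_i$.
\begin{proof}
For $j\geq i$ the map $F_j\to A_i$ factors through $A_j$, so the image of $F_{j+1}$ is twice the image of $F_j$.
Thus the image of $F_j$ is $2^{j-i}A_i$, and these subgroups have trivial intersection.
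\end{proof}
\end{lemma}

\begin{lemma}\label{lemmaFoxNonzero}
Some Fox derivative $\partial u/\partial x_i$ has nonzero image in $\Z[F/F_\infty]$.
\begin{proof}
Suppose not. Then, for every $j$, the boundary map \eqref{eqBoundary} of $X_{F/F_j}$ is zero.
This means that every lift of the loop $u$ is null-homologous in the $1$-skeleton of this covering, whose fundamental group is $F_j$.
Hence $\llangle u\rrangle\leq[F_j,F_j]$. It follows that $A_j$ is the abelianization of $F_j$ and that $F_{j+1}=F_j^2[F_j,F_j]$.

Now every homomorphism from $F$ to a finite $2$-group kills some $F_j$, since the Frattini series of a finite $2$-group reaches the trivial group.
Free groups are residually finite $2$-groups, so $F_\infty=1$.
This contradicts $1\neq u\in F_\infty$.
\end{proof}
\end{lemma}

The next lemma is the leading term argument.

\begin{lemma}\label{lemmaLeadingTerm}
Let $\Lambda=\Lambda_0\geq\Lambda_1\geq\cdots\geq\Lambda_h$ be normal subgroups of a group $\Lambda$.
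Suppose that for each $i<h$ there is a homomorphism $\theta_i$ from $\Lambda_i$ to a free abelian group, with $\ker\theta_i\leq\Lambda_{i+1}$.
Let $0\neq D\in\Z[\Lambda]$ be such that the elements of its support are pairwise distinct modulo $\Lambda_h$.
Then $yD\neq0$ for every $0\neq y\in\Z[\Lambda]$.
\begin{proof}
We use induction on $h$.
If $h=0$, then $D$ is a nonzero multiple of one group element and the claim is clear.

Let $h>0$. Choose a translation invariant total order on the target of $\theta_0$, and grade $\Z[\Lambda]$ by $\theta_0$.
Let $y'$ and $D'$ be the nonzero homogeneous components of highest degree of $y$ and $D$.
Then $y'D'$ is a homogeneous component of $yD$, so it is enough to show that $y'D'\neq0$.

Take $a$ in the support of $y'$ and $b$ in the support of $D'$, and write $y'=ay''$ and $D'=D''b$.
Then $y''$ and $D''$ are nonzero elements of $\Z[\ker\theta_0]\subseteq\Z[\Lambda_1]$.
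The elements of the support of $D''$ are still pairwise distinct modulo $\Lambda_h$.
By the induction hypothesis for $\Lambda_1\geq\cdots\geq\Lambda_h$, we have $y''D''\neq0$.
\end{proof}
\end{lemma}

\begin{proposition}\label{propVirtuallyAbelian}
There is $h\geq0$ such that $H_2(X_\Lambda;\Z)=0$ for $\Lambda=F/K_h$.
\begin{proof}
Let $D_\infty\in\Z[F/F_\infty]$ be a nonzero Fox derivative, as given by Lemma~\ref{lemmaFoxNonzero}.
Its support is finite, so there is $h$ such that the elements of the support are pairwise distinct modulo $F_h$.
Put $\Lambda=F/K_h$ and $\Lambda_i=F_i/K_h$ for $i\leq h$.

By Lemma~\ref{lemmaIntersection} we have $F_\infty\leq K_h\leq F_h$.
So $D_\infty$ maps to a nonzero element $D\in\Z[\Lambda]$, and the elements of the support of $D$ are pairwise distinct modulo $\Lambda_h$.
For $i<h$, the projection $\Lambda_i\to A_i$ has kernel $K_i/K_h\leq\Lambda_{i+1}$.
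By Lemma~\ref{lemmaLeadingTerm}, the map $y\mapsto yD$ is injective, and therefore so is the map \eqref{eqBoundary}.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Take $\Lambda$ as in Proposition~\ref{propVirtuallyAbelian}.
It contains the free abelian group $A=A_h$ as a subgroup of finite index $d=[F:F_h]$.
Over the commutative domain $\Z[A]$, the boundary map of $X_\Lambda$ is an injective map $\Z[A]^d\to\Z[A]^{nd}$.
Its matrix therefore has a nonzero $d\times d$ minor $\Delta\in\Z[A]$.

Choose a homomorphism $\psi\colon A\to\Z$ that is injective on the finite support of $\Delta$.
Then the induced map $\psi_*\colon\Z[A]\to\Z[t^{\pm1}]$ does not kill $\Delta$.
Let
\[\Xhat=(X_\Lambda\times\Z)/A,\qquad\text{where } a\cdot(x,k)=(ax,\,k-\psi(a)).\]
Translation of the second coordinate gives a free action of $\Z$ by deck transformations, and the quotient $X_\Lambda/A$ is finite.
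So $\Xhat$ is a periodic covering of $X$.
Its chain complex is obtained from that of $X_\Lambda$ by extending scalars along $\psi_*$.
Since $\psi_*(\Delta)\neq0$, its boundary map in degree $2$ is injective.
\end{proof}

\section{Word maps on $\SU(N)$}\label{sectionWordMaps}

The first half of Theorem~\ref{thmD} uses monomial matrices, as in~\cite{ET,ST}.
The new point is that the finite quotients of a periodic covering with $H_2=0$ have bounded second Betti number.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $\Xhat$ be the covering given by Theorem~\ref{thmC}, and let $d$ be the number of $\Z$-orbits of its vertices.
Its boundary map is a $d\times nd$ matrix over $\Z[t^{\pm1}]$ with a nonzero $d\times d$ minor. Let $b$ be the number of nonzero complex roots of this minor.
We show that $c=d(b+1)$ works.

The finite covering $X_k=\Xhat/k\Z$ has $dk$ vertices and $dk$ two-cells.
Over $\C$, its boundary map is the direct sum of the specializations of the matrix at the $k$-th roots of unity, and all but at most $b$ of these are injective.
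Hence $X_k$ has a set $\Phi$ of at least $dk-db$ two-cells with linearly independent boundaries.
There is one $2$-cell for each vertex, so we regard $\Phi$ as a subset of the vertex set $V$.

If $N\leq d$ there is nothing to prove. Otherwise choose $k\geq1$ with $dk<N\leq dk+d$.
Conjugating, we may assume that $g$ is diagonal. Index its first $dk$ diagonal entries as $(\lambda_v)_{v\in V}$.
Apply Proposition~\ref{propDegree} with $G=1$ and $m=1$.
It gives numbers $\tau_e\in\U(1)$ such that, for each $v\in\Phi$, the lift of $u$ at $v$ takes the value $\lambda_v$.

Let $a_i$ act on the basis row vectors $\mathbf{e}_v$, for $v\in V$, by $\mathbf{e}_v\,a_i=\tau_{(v,i)}\,\mathbf{e}_{vx_i}$.
On the remaining $N-dk\geq1$ basis vectors, let it act by a diagonal unitary matrix, chosen so that $\det a_i=1$.
As in the proof of Lemma~\ref{lemmaWreath}, the matrix $u(a_1,\ldots,a_n)$ is diagonal and its entry at $v\in\Phi$ is $\lambda_v$.
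Thus $\rk(u(a_1,\ldots,a_n)-g)\leq N-|\Phi|\leq d(b+1)$.

For the second statement, let $N$ be even and let $\zeta=e^{2\pi\mathbf{i}/N}$, so that $\zeta I\in\SU(N)$.
Suppose that $PQP^{-1}Q^{-1}=\zeta I$, where $P=a_1^2$ and $Q=a_2a_1a_2^{-1}$.
Then $Q$ is conjugate to $\zeta Q$ and $P$ is conjugate to $\zeta P$.
So the spectrum of each is a coset of the group of $N$-th roots of unity, and all the eigenvalues are simple.
Since $a_1$ is conjugate to $Q$ and $N$ is even, $a_1$ has two opposite eigenvalues.
Then $P=a_1^2$ has a repeated eigenvalue, which is a contradiction.
\end{proof}

\section{Solving equations in finite groups}\label{sectionMain}

It remains to combine the results of Sections~\ref{sectionReduction}--\ref{sectionCoverings}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Fix a faithful representation $\rho_0\colon G\to\U(m)$.
Let $R_0\subseteq\C$ be the ring generated by the entries of the matrices $\rho_0(g)$ together with, for each $g\neq1$, the inverse of one nonzero entry of $\rho_0(g)-I$.
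For every homomorphism from $R_0$ to a field $k$, we then obtain a faithful representation $G\to\GL_m(k)$.

Let $E_0$ be a set of representatives for the $\Z$-orbits of edges of $\Xhat$, so that the edge set is $E_0\times\Z$.
The set $E_0$ is finite. Let $\mathbb{G}=\GL_m^{E_0}$, regarded as an affine scheme over $R_0$.
An assignment of matrices in $\GL_m(k)$ to the edges of $\Xhat$ is a sequence $(\tau_i)_{i\in\Z}$ in $\mathbb{G}(k)$.

By Definition~\ref{defLift}, translating a $2$-cell $f$ shifts the indices of the variables in $w_f$ and leaves its coefficients unchanged.
There are finitely many orbits of $2$-cells.
So there is $\lambda\geq1$ such that each orbit has a representative whose equation involves only $\tau_0,\ldots,\tau_\lambda$.
These finitely many equations define a closed subscheme $Y\subseteq\mathbb{G}^{\lambda+1}$.
A sequence solves the lifted system of $\Xhat$ if and only if $(\tau_i,\ldots,\tau_{i+\lambda})\in Y(k)$ for all $i\in\Z$.

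Put $S=\mathbb{G}^\lambda$, and let $Z\subseteq S\times S$ be the image of $Y$ under the closed immersion
\[(\tau_0,\ldots,\tau_\lambda)\mapsto\bigl((\tau_0,\ldots,\tau_{\lambda-1}),\,(\tau_1,\ldots,\tau_\lambda)\bigr).\]
By Corollary~\ref{coroUnitarySolution}, the lifted system has a solution in $\U(m)\subseteq\GL_m(\C)$.
The points $p_i=(\tau_i,\ldots,\tau_{i+\lambda-1})$ of this solution form an infinite path over $\C$.
By Proposition~\ref{propPeriodic}, there is a periodic path over a finite field $\F$, say of period $l$.

The first coordinates of this path, extended periodically to all of $\Z$, form a solution of the lifted system of $\Xhat$ in $\GL_m(\F)$.
It is invariant under $l\Z$, so it descends to a solution of the lifted system of the finite covering $\Xhat/l\Z$.
The finite group $\GL_m(\F)$ contains $G$, and Lemma~\ref{lemmaWreath} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
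Since $\varepsilon(w)\neq1$, Theorem~\ref{thmC} provides a periodic covering of $X(w)$ with trivial second homology.
Now apply Theorem~\ref{thmB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coroInfinite}]
Let $K\triangleleft G$ have finite index.
The image of $w$ in $(G/K)*F$ has the same content as $w$.
By Theorem~\ref{thmA}, there is a homomorphism from $(G*F)/\llangle w\rrangle$ to a finite group $H_K$ whose composition with the map from $G$ has kernel exactly $K$.
This proves (i). If $G$ is residually finite, it embeds in $\prod_KH_K$, and this proves (ii).

Hall's group is locally finite, and every finite overgroup of one of its finite subgroups $G_0$ embeds in it by a map that is the identity on $G_0$~\cite{Hall}.
Given an element $g$, let $G_0$ be generated by $g$ and the coefficients of $w$.
Applying Theorem~\ref{thmA} to $wg^{-1}\in G_0*F$ proves (iii).
\end{proof}

\begin{remark}\label{remarkTwoEquations}
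In Theorem~\ref{thmB}, the periodic covering cannot be replaced by an arbitrary covering.
Let $g\neq1$ be an element of a finite group $G$, and consider the system
\[(x_2x_1x_2^{-1})\,x_1\,(x_2x_1x_2^{-1})^{-1}=x_1^2,\qquad[x_1,x_3]=g.\]
The first relator is not a proper power, so its $2$-complex is aspherical, and $x_1$ has infinite order in its fundamental group by the Freiheitssatz~\cite{LS}.
The complex of the system is obtained from it by gluing a torus along the loop $x_1$, so it is aspherical too.
Its universal covering has trivial second homology, and the system is solvable over $G$ by Theorem~\ref{thmNT}.
However, in a finite group the first equation forces $x_1=1$~\cite{Baumslag}, and then the second one fails.
\end{remark}

\end{document}
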